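\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\advance\textwidth20mm \advance\hoffset-10mm
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\one{\mathbf{1}}
\newcommand\capa{\operatorname{cap}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[The $L^p$ Dirichlet problem for polyharmonic operators]
{The $L^p$ Dirichlet problem for polyharmonic operators can fail below the exponent $2m/(m-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^p$ Dirichlet problem for $\Delta^m$ in bounded Lipschitz domains of $\R^n$ is known to be solvable for $2\le p\le 2m/(m-1)$ if $n\le 2m+2$. The counterexamples of Pipher and Verchota require $p>2m/(m-1)$, whatever the dimension.

We prove that for every $m\ge4$ and all large $n$ the problem can fail, even for smooth data, at some $p<2m/(m-1)$. If $m$ is large, this happens for all $n\ge 2m+23$. For $m\ge5$ we also show that solutions with smooth data need not belong to $W^{m,p}$ for some $p<2+1/m$.
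\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded Lipschitz domain and let $m\ge2$. The nontangential maximal function of $f$ is
\[
f^*(Z)=\sup\{|f(X)|\colon X\in\Omega,\ |X-Z|<a\dist(X,\partial\Omega)\},\qquad Z\in\partial\Omega,
\]
where $a=a(\Omega)$ is large enough. In the Dirichlet problem $(D)_p$ one looks for a solution of $\Delta^m w=0$ with $(\nabla^{m-1}w)^*\in L^p(\partial\Omega)$, whose derivatives of order at most $m-1$ have prescribed compatible boundary values in $L^p(\partial\Omega)$.

The problem $(D)_2$ is uniquely solvable. This was proved by B.~Dahlberg, C.~Kenig, and G.~Verchota \cite{DKV} for $m=2$, and by G.~Verchota \cite{Ver} for all $m$; see also \cite{PV2}. For $\psi\in C_c^\infty(\R^n)$, let $w_\psi$ be the variational solution:
\[
\Delta^m w_\psi=0\ \text{ in }\Omega,\qquad w_\psi-\psi\in H^m_0(\Omega).
\]
By \cite{Ver,PV2}, the solution of $(D)_2$ with the data of $\psi$ satisfies $(\nabla^m w)^*\in L^2(\partial\Omega)$, so it coincides with $w_\psi$. Hence, if $(D)_p$ is solvable for some $p>2$, then $(\nabla^{m-1}w_\psi)^*\in L^p(\partial\Omega)$ for every $\psi$.

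Put
\[
p_m=\frac{2m}{m-1}.
\]
J.~Pipher and G.~Verchota \cite{PV1,PV3} showed that $(D)_p$ may fail for every $p>p_m$ if $n\ge 2m+1$. Z.~Shen \cite{She1} proved solvability for $2\le p<2(n-1)/(n-3)+\varepsilon$, $n\ge4$, where $\varepsilon=\varepsilon(\Omega)>0$. He also obtained the sharp range $2\le p<p_m+\varepsilon$ for $n=2m+2$, and for $m=2$, $n=7$. In higher dimensions it has remained open whether $p_m$ is still the critical exponent; see \cite{She1,She2} and the survey \cite{BM}.

Our main result is a negative answer for all $m\ge4$.

\begin{theorem}\label{thm-1}
For every $m\ge4$ there is $n_0(m)$ with the following property. If $n\ge n_0(m)$, then there exist a bounded Lipschitz domain $\Omega\subset\R^n$, a function $\psi\in C_c^\infty(\R^n)$, and an exponent $2<p<p_m$ such that
\[
(\nabla^{m-1}w_\psi)^*\notin L^p(\partial\Omega).
\]
In particular, $(D)_p$ and $(D)_{p_m}$ are not solvable in $\Omega$. For all sufficiently large $m$ one can take $n_0(m)=2m+23$.
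\end{theorem}

For estimates in $W^{m,p}(\Omega)$, the corresponding counterexamples require $p>2+1/m$; see J.~Geng \cite[Sect.~5]{Gen}. This exponent is not critical in high dimensions either.

\begin{theorem}\label{thm-2}
Let $m\ge5$ and $n\ge n_0(m)$. Then there exist a bounded Lipschitz domain $\Omega\subset\R^n$, a function $\psi\in C_c^\infty(\R^n)$, and an exponent $2<p<2+1/m$ such that $w_\psi\notin W^{m,p}(\Omega)$.
\end{theorem}

The dimensions in Shen's sharp results are those in which V.~Maz'ya \cite{Maz} proved that solutions are bounded and that capacitary potentials lie between $0$ and $2$. Recently H.~Li \cite{Li} constructed unbounded solutions in higher dimensions by removing from a ball a sequence of shrinking copies of a compact set. We also use obstacles that amplify a solution. In \cite{Li} the amplification takes place at one point. Here it has to take place on average over a boundary set of dimension close to $n-2m-1$, and it has to outweigh the damping caused by the obstacles themselves.

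To compare these two effects we use two devices that have analogues in the work of D.~Gorbachev, V.~Ivanov, and S.~Tikhonov on Pitt's inequality \cite{GIT}. The first is the reduction to the Hankel transform, which gives explicit quantities depending monotonically on the parameters. The second, which goes back to W.~Beckner \cite{Bec}, is to differentiate an exact $L^2$ identity with respect to the exponent and so obtain a logarithmic condition.

The paper has the following structure. Section~\ref{sec-rad} treats a radial problem with concentric spheres. It leads to a quotient $Q(p)$ with $Q(2)=1$, and we show that $Q(p)>1$ is possible. Section~\ref{sec-thin} contains two lemmas on solutions near thin sets. In Section~\ref{sec-dom} we construct the domain, whose boundary contains a self-similar Cantor set. In Section~\ref{sec-proof} we show that the $p$-th power of the solution gains a factor close to $Q(p)$ in each generation, and we prove both theorems. Section~\ref{sec-last} lists what remains open.

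Throughout, functions are real-valued,
\[
n=d+1,\qquad s=d-2m\ge1,\qquad
\cE(u,\phi)=\int\nabla^m u\cdot\nabla^m\phi,\qquad \cE(u)=\cE(u,u),
\]
and points of $\R^n$ are written as $X=(x,z)$ with $x\in\R^d$. The form $\cE$ is used both in $\R^d$ and in $\R^n$.

\section{The problem on radial functions}\label{sec-rad}

Let $\Phi(x)=c|x|^{-s}$, $c>0$, be the fundamental solution of $(-\Delta)^m$ in $\R^d$, and let $\sigma_R$ be the normalized surface measure on the sphere $|x|=R$. The Fourier transform of $\sigma_R$ is $j_{\lambda}(R|\xi|)$, where $j_\lambda$ is the normalized Bessel function of order $\lambda=d/2-1$. Thus the mutual energy of two spheres is a Hankel transform:
\[
G(R,R')=\iint\Phi(x-y)\,d\sigma_R(x)\,d\sigma_{R'}(y)
=C\int_0^\infty j_\lambda(Rt)j_\lambda(R't)\,t^{s-1}\,dt.
\]
Set
\[
\beta_{m,j}=\prod_{i=0}^{j-1}\frac{m-1-i}{2m-2-i}\quad(0\le j<m),\qquad \beta_{m,j}=0\quad(j\ge m).
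\]
These numbers are nondecreasing in $m$ and tend to $2^{-j}$ as $m\to\infty$.

\begin{lemma}\label{lem-G}
If $0<\rho\le1$, then $G(R,\rho R)=G(1,1)R^{-s}P(\rho)$, where
\[
P(\rho)=\sum_{j\ge0}\beta_{m,j}\,\frac{(s/2)_j}{j!}\,(1-\rho^2)^j .
\]
\end{lemma}

\begin{proof}
By the Weber--Schafheitlin formula \cite[\S13.4]{Wat}, $G(R,\rho R)$ is a constant multiple of $R^{-s}\,{}_2F_1(1-m,s/2;d/2;\rho^2)$. It remains to apply the identity
\[
{}_2F_1(-k,b;c;t)=\frac{(c-b)_k}{(c)_k}\,{}_2F_1(-k,b;b-c-k+1;1-t)
\]
with $k=m-1$, $b=s/2$, $c=d/2$, for which $b-c-k+1=2-2m$.
\end{proof}

Fix radii $1=R_1>\dots>R_J>0$ and write $\sigma_j$ for $\sigma_{R_j}$. The matrix $G=(G(R_j,R_l))$ is positive definite. Let $G_{<j}$ be its leading block of order $j-1$, let $g_j=(G_{lj})_{l<j}$, and let $\one$ denote a column of ones. For $0<W\le\infty$ put
\[
A_j(W)=1-g_j^T(G_{<j}+W^{-1}I)^{-1}\one,\qquad
\tau_j(W)=G_{jj}-g_j^T(G_{<j}+W^{-1}I)^{-1}g_j>0.
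\]
Write $A_j=A_j(\infty)$, $\tau_j=\tau_j(\infty)$, and $c_j=A_j^2/\tau_j$. Gaussian elimination gives the identity
\begin{equation}\label{L2}
\sum_{j=1}^J c_j=\one^TG^{-1}\one=:C_* .
\end{equation}
We always assume that all $A_j\ne0$, and we define
\[
Q(p)=\frac{1}{(p-1)\,C_*}\sum_{j=1}^J c_j|A_j|^{p-2}.
\]
This quotient does not change if $G$ is multiplied by a positive constant. By \eqref{L2}, $Q(2)=1$. The derivative $Q'(2)$ is positive exactly when
\begin{equation}\label{log}
\sum_{j=1}^J c_j\bigl(\ln|A_j|-1\bigr)>0.
\end{equation}
Since $t^{p-2}\ge1+(p-2)\ln t$, condition \eqref{log} implies $Q(p)>1$ for all $p>2$.

The quotient $Q$ arises as follows. For $\mu=\sum W_j\sigma_j$ with $0\le W_j<\infty$, there is a unique radial function $v=v[\mu]$ satisfying
\[
v=1-\Phi*(v\mu).
\]
Indeed, its values on the spheres solve a linear system with the invertible matrix $I+G\operatorname{diag}(W_j)$. This function belongs to $H^m_{\mathrm{loc}}(\R^d)$, is bounded and continuous, and depends continuously on $(W_j)$ in the uniform norm. Moreover,
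\[
(-\Delta)^mv+v\mu=0,\qquad v(x)=1+O(|x|^{-s})\quad\text{as }|x|\to\infty.
\]
If $\mu=W(\sigma_1+\dots+\sigma_{j-1})+t\sigma_j$, then eliminating the first $j-1$ unknowns gives
\begin{equation}\label{vj}
v(R_j)=\frac{A_j(W)}{1+t\tau_j(W)}.
\end{equation}
Therefore, for $p\ge2$,
\begin{equation}\label{Hp}
H_p(W):=\sum_{j=1}^J\int_0^W\Bigl|\frac{A_j(W)}{1+t\tau_j(W)}\Bigr|^p\,dt\longrightarrow C_*Q(p)\qquad\text{as }W\to\infty.
\end{equation}

\begin{lemma}\label{lem-Q}
The radii can be chosen so that
\begin{itemize}
\item[(a)] $Q(p_4)>1$, if $m=4$ and $s$ is large enough;
\item[(b)] \eqref{log} holds, if $m\ge5$ and $s$ is large enough depending on $m$;
\item[(c)] \eqref{log} holds for all $s\ge22$, if $m$ is large enough.
\end{itemize}
\end{lemma}

\begin{proof}
We normalize $G(1,1)=1$, so that $A_1=c_1=1$. Take $R_j=\rho^{j-1}$, and put $E=\rho^{-s}$, $a=P(\rho)$, $b=P(\rho^2)$. For $J=3$, Lemma~\ref{lem-G} gives
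\[
G=\begin{pmatrix}1&a&b\\ a&E&Ea\\ b&Ea&E^2\end{pmatrix},\qquad A_2=1-a,\qquad \tau_2=E-a^2,
\]
\[
A_3=1-b+\frac{a(a-1)(E-b)}{E-a^2},\qquad \tau_3=E^2-b^2-\frac{a^2(E-b)^2}{E-a^2}.
\]
For $J=2$, condition \eqref{log} reads
\begin{equation}\label{two}
\frac{(a-1)^2}{E-a^2}\,\bigl(\ln(a-1)-1\bigr)>1.
\end{equation}
The left-hand side increases with $a$ for $1+e<a<\sqrt E$.

To prove (a) and (b), fix $E=e^5$ and let $s\to\infty$. Then $a\to \pi_m(5)$ and $b\to\pi_m(10)$, where $\pi_m(t)=\sum_j\beta_{m,j}t^j/j!$. It suffices to check the strict inequalities for these limits.

If $m\ge7$, then $9.24<\pi_7(5)\le\pi_m(5)<\sqrt E$. So the left-hand side of \eqref{two} exceeds $1.07\cdot1.10>1$.

If $m=4,5,6$, we take $J=3$. The limiting values, rounded down, are as follows:
\[
\begin{array}{c|cc|cc|cc}
m&a&b&|A_2|&c_2&|A_3|&c_3\\ \hline
4&7.04166&24.33333&6.04&0.369&30.0&0.065\\
5&8.03869&34.57142&7.03&0.591&43.3&0.173\\
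6&8.73726&44.22751&7.73&0.830&54.4&0.346
\end{array}
\]
The sum in \eqref{log} exceeds $0.03$ for $m=5$ and $0.8$ for $m=6$. For $m=4$ we have $p_4=8/3$, and
\[
C_*\bigl(Q(p_4)-1\bigr)=\sum_j c_j\Bigl(\frac35|A_j|^{2/3}-1\Bigr)>-0.4+0.36+0.31>0.
\]

To prove (c), take $J=2$ and $E=(3/2)^{11}$. Regard $a$ as a continuous function of $s\in[22,\infty]$. As $m\to\infty$, it increases to the continuous function
\[
\Bigl(\frac{2}{1+\rho^2}\Bigr)^{s/2}=\sqrt E\,\bigl(\cosh(s^{-1}\ln E)\bigr)^{-s/2}.
\]
Since $t^{-1}\ln\cosh t$ increases, this function is smallest at $s=22$, where it equals $(6/5)^{11}>7.43$. By Dini's theorem, $a\ge7.42$ for all $s\ge22$ once $m$ is large. Also $a^2<E$, because $\tau_2>0$. Thus the left-hand side of \eqref{two} exceeds $1.31\cdot0.85>1$.
\end{proof}

\section{Solutions near thin sets}\label{sec-thin}

Functions in $H^m_0(\Omega)$ are extended by zero. We call $u\in H^m_0(\Omega)$ a \emph{solution in a ball} $B$ if $\cE(u,\phi)=0$ for all $\phi\in H^m_0(\Omega)$ with compact support in $B$. Such functions satisfy Caccioppoli's inequality: if $B_{2\rho}\subset B$, then
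\begin{equation}\label{cacc}
\sum_{j=0}^m\rho^{2j}\int_{B_\rho}|\nabla^ju|^2\le C\int_{B_{2\rho}}u^2 .
\end{equation}
The usual proof tests with $\chi^{2m}u$ for a cutoff function $\chi$, so $C$ does not depend on $\Omega$. We write
\[
[f]_\rho=\Bigl(\frac1{|B_\rho|}\int_{B_\rho}f^2\Bigr)^{1/2}.
\]

The next lemma is proved by Campanato's iteration method.

\begin{lemma}\label{lem-thin}
Let $u$ be a solution in $B_1$ and let $0<r<1$. Suppose that $\zeta\in C^\infty(\R^n)$ equals $1$ near $B_1\setminus\Omega$ and that
\[
\|\zeta(\rho\,\cdot)\|^2_{H^m(B_1)}\le M(\rho+r/\rho),\qquad r\le\rho\le1.
\]
Let $b$ be the mean of $u$ over $B_{\sqrt r}$. Then
\[
[u-b]_\rho\le C(\rho+r/\rho)^\beta[u]_1,\qquad r\le\rho\le1,
\]
where $\beta>0$ depends only on $m,n$, and $C$ only on $m,n,M$.
\end{lemma}

\begin{proof}
Let $e(\rho)=\inf_{c\in\R}[u-c]_\rho$ and $\varepsilon=\|\zeta\|_{H^m(B_1)}$. Take $\chi\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$, and put $f=\chi(-\Delta)^mu$. By \eqref{cacc}, $\|f\|_{H^{-m}}\le C[u]_1$. For smooth $\phi$, the function $(1-\zeta)\chi\phi$ is an admissible test function. Hence
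\[
|\langle f,\phi\rangle|=|\cE(u,\zeta\chi\phi)|\le C\varepsilon[u]_1\|\phi\|_{C^m},
\]
and so $\|f\|_{H^{-m-n}}\le C\varepsilon[u]_1$. By interpolation, $\|f\|_{H^{-2m}}\le C\varepsilon^{m/n}[u]_1$.

The convolution of $f$ with the fundamental solution in $\R^n$ obeys the same bound in $L^2(B_1)$. Subtracting it from $u$, we get a function that is polyharmonic in $B_{1/4}$. The interior gradient estimate for this function yields
\[
e(\theta)\le C\theta\,e(1)+C\theta^{-n/2}\varepsilon^{m/n}[u]_1,\qquad 0<\theta\le1/8.
\]

Fix $\theta$ with $C\theta\le1/2$, and apply this estimate at the scales $\rho_j=\theta^j\ge r$. Let $e_j=e(\rho_j)$, let $m_j$ be the mean of $u$ over $B_{\rho_j}$, and let $\omega_j=(\rho_j+r/\rho_j)^{m/(2n)}$. Then
\[
e_{j+1}\le\tfrac12e_j+C\omega_j(|m_j|+e_j),\qquad |m_{j+1}-m_j|\le C_1e_j.
\]
Consequently, $y_j=|m_j|+(2C_1+1)e_j$ satisfies $y_{j+1}\le(1+C\omega_j)y_j$. The sum $\sum\omega_j$ is bounded independently of $r$, so $y_j\le C[u]_1$.

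The recursion for $e_j$ now gives $e_j\le C(\rho_j+r/\rho_j)^\beta[u]_1$, provided that $0<\beta\le m/(2n)$ and $\theta^\beta>1/2$. It remains to add up the differences $|m_{j+1}-m_j|$ over the scales between $\rho$ and $\sqrt r$. They are dominated by a geometric series whose largest term corresponds to $\rho$.
\end{proof}

\begin{lemma}\label{lem-liou}
Let $\mu=\sum W_j\sigma_j$ with $0\le W_j<\infty$. Suppose that $w\in H^m_{\mathrm{loc}}(\R^n)$ satisfies
\begin{equation}\label{hom}
\cE(w,\phi)+\iint w\phi\,d\mu(x)\,dz=0,\qquad \phi\in C_c^\infty(\R^n),
\end{equation}
and that $[w]_\rho\to0$ as $\rho\to\infty$. Then $w=0$.
\end{lemma}

\begin{proof}
Since $\mu\ge0$, inequality \eqref{cacc} holds for solutions of \eqref{hom}. Using difference quotients, we see that every $\partial_z^kw$ is again a solution. By \eqref{cacc}, $[\partial_z^kw]_\rho=o(\rho^{-k})$. Hence $\partial_z^kw=0$ for $k\ge n/2$, and $w$ is a polynomial in $z$.

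Its leading coefficient $f(x)$ solves $(-\Delta)^mf+f\mu=0$ in $\R^d$, and $[f]_\rho\to0$. The function $f+\Phi*(f\mu)$ is polyharmonic in $\R^d$ and its mean squares over large balls tend to zero, so it vanishes. Thus $f=-\Phi*(f\mu)$ has finite energy, and $\cE(f)+\int f^2\,d\mu=0$. Hence $f=0$.
\end{proof}

We also recall some standard facts on capacity; see \cite{Maz}. For a compact set $K\subset\R^d$, let
\[
\capa K=\inf\{\cE(\phi)\colon \phi\in C_c^\infty(\R^d),\ \phi=1\text{ near }K\}.
\]
Then $\capa(a+rK)=r^s\capa K$, and $\capa K\ge(\iint\Phi(x-y)\,d\mu(x)\,d\mu(y))^{-1}$ for every probability measure $\mu$ on $K$. Minimizing sequences converge in energy to the capacitary potential $U_K$. The distribution $(-\Delta)^mU_K$ is supported in $K$ and has total mass $\capa K$. If $K\subset\overline{B_2}$, then
\begin{equation}\label{decay}
|\nabla^jU_K(x)|\le C_j|x|^{-s-j},\qquad |x|\ge4,
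\end{equation}
with $C_j$ independent of $K$.

\section{Construction of the domain}\label{sec-dom}

Fix the radii $R_j$ and a number $\Theta\ge2$. The construction depends on a large integer $N_0$. From now on, $o(1)$ refers to $N_0\to\infty$. Constants $C$ may depend on $m$, $d$, the radii, and $\Theta$, but not on $N_0$.

\subsection*{The Cantor set}
Choose points $\omega_1,\dots,\omega_{N_0}$ on the unit sphere of $\R^d$, at mutual distances at least $\kappa_dN_0^{-1/(d-1)}$, such that
\begin{equation}\label{equi}
\frac1{N_0}\sum_{l\le\theta N_0}\delta_{\omega_l}\longrightarrow\theta\sigma_1\quad\text{weakly},\qquad 0\le\theta\le1.
\end{equation}
To find such points, take a uniformly distributed sequence and a finite partition of the sphere into Jordan measurable cells of positive measure. Let $\kappa_d>0$ be small. For large $N_0$, a maximal $\kappa_dN_0^{-1/(d-1)}$-separated set has more points in each cell than the first $N_0$ terms of the sequence have. Replace these terms by distinct points of the separated set from the same cells, and refine the partition slowly as $N_0\to\infty$.

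Define $N$, $r$, $\ell$, and $a_1,\dots,a_N$ by
\[
N=JN_0,\qquad N_0r^s=\Theta,\qquad \ell=\kappa_dR_JN_0^{-1/(d-1)},\qquad a_{(j-1)N_0+l}=R_j\omega_l.
\]
For large $N_0$ the points $a_i$ are $\ell$-separated. Since $s<d-1$, we have $r/\ell\to0$. Also $r^s\ell^{1-d}\le C$, and
\begin{equation}\label{count}
\#\{i\colon|a_i-x|\le\rho\}\le C\bigl(1+(\rho/\ell)^{d-1}\bigr),\qquad x\in\R^d,\ \rho>0,
\end{equation}
where the constant in \eqref{count} does not depend on $\Theta$.

Let $K\subset\overline{B_2}$ be the self-similar set
\[
K=\bigcup_{i=1}^NK_i,\qquad K_i=a_i+rK.
\]
The pieces $K_i$ are at mutual distances at least $\ell/2$. Each $y\in K$ has a unique address $(i_1,i_2,\dots)$, for which $y=\sum_{k\ge1}r^{k-1}a_{i_k}$. Put $\gamma=\capa K$. Fix $\chi_0\in C_c^\infty(B_5)$ equal to $1$ on $B_4$, and set
\[
\zeta_i(x)=\chi_0\bigl((x-a_i)/r\bigr).
\]

\begin{lemma}\label{lem-cap}
For large $N_0$ we have $\gamma_*\le\gamma\le C_*+o(1)$, where $\gamma_*>0$ does not depend on $\Theta$ or $N_0$.
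\end{lemma}

\begin{proof}
Consider the natural self-similar probability measure on $K$. Let $I_0$ be the part of its energy that comes from pairs of points in different pieces $K_i$. By \eqref{count} and $s<d-1$,
\[
I_0\le CN^{-2}\sum_{i\ne j}|a_i-a_j|^{-s}\le C,
\]
with $C$ independent of $\Theta$. The whole energy equals $\sum_{k\ge0}(Nr^s)^{-k}I_0\le2I_0$. This proves the lower bound.

For the upper bound, let $Gq=\one$. The radial function $\sum q_j\Phi*\sigma_j$ equals $1$ on all the spheres and has energy $C_*$. Hence, for any $\varepsilon>0$, there is a radial $\phi\in C_c^\infty(\R^d)$ that equals $1$ on the spheres and has $\cE(\phi)\le C_*+\varepsilon$. The function $\phi+(1-\phi)\sum\zeta_i$ equals $1$ near $K$. On the support of $\zeta_i$ we have $|1-\phi|\le C_\phi r$. Therefore
\[
\cE\Bigl((1-\phi)\sum\zeta_i\Bigr)\le C_\phi Nr^{d+2-2m}=C_\phi J\Theta r^2\to0.\qedhere
\]
\end{proof}

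For $t=j-1+\theta\in[0,J]$ with $0\le\theta\le1$, put
\[
\nu_t=\Theta(\sigma_1+\dots+\sigma_{j-1}+\theta\sigma_j).
\]
Define
\[
\lambda_i=v[\gamma\nu_{i/N_0}](a_i),\qquad i=1,\dots,N.
\]

\begin{lemma}\label{lem-sum}
Suppose that $p>2$ and $Q(p)>1$. Then there are $\Theta\ge2$, $q>1$, and $\lambda_*>0$ such that, for all large $N_0$,
\[
r^s\sum_{i=1}^N|\lambda_i|^p\ge q,\qquad \min_i|\lambda_i|\ge\lambda_*.
\]
\end{lemma}

\begin{proof}
Take $1<q<q'<Q(p)$. By \eqref{Hp}, we can choose $\Theta$ so that $H_p(W)\ge q'C_*$ and $|A_j(W)|\ge|A_j|/2$ for all $W\ge\gamma_*\Theta$. By Lemma~\ref{lem-cap}, the number $W=\gamma\Theta$ stays in a compact subset of this range. Formula \eqref{vj} gives
\[
\lambda_{(j-1)N_0+l}=\frac{A_j(W)}{1+(l/N_0)W\tau_j(W)}.
\]
This proves the lower bound for $|\lambda_i|$. Since $r^s=W/(\gamma N_0)$, the sum in question is a Riemann sum, and it equals $\gamma^{-1}H_p(W)+o(1)\ge q'-o(1)$.
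\end{proof}

\subsection*{The Lipschitz graph}
To a point $y\in K$ with address $(i_1,i_2,\dots)$ we assign the height
\[
h(y)=-\frac1{rN}\sum_{k\ge1}r^{k-1}i_k,\qquad Z_y=(y,h(y))\in\R^n.
\]
Then
\begin{equation}\label{height}
-2\le h(y)+\frac{i}{rN}\le0,\qquad y\in K_i.
\end{equation}
If two addresses first differ at the place $k$, then $|y-y'|\ge r^{k-1}\ell/2$ and $|h(y)-h(y')|\le2r^{k-2}$. So $h$ is Lipschitz on $K$ with constant $L_0=4/(r\ell)$.

Choose $\phi_*\in C_c^\infty(\R^d)$ and an open set $K'$ such that
\[
K\subset K'\subset B_3,\qquad \phi_*=1\ \text{ on }K',\qquad \cE(\phi_*-U_K)\le r.
\]
Put $K_i'=a_i+rK'$. Then choose $L>L_0$ so large that
\[
\delta:=\frac{L_0+1}{L-L_0}\le r^2\dist(K,\partial K').
\]
Define
\[
\varphi(x)=\max_{y\in K}\bigl(h(y)-L|x-y|\bigr),\qquad F=\{(x,z)\colon z\le\varphi(x)\},
\]
\[
\Omega=\{(x,z)\colon|x|<5,\ \varphi(x)<z<5\}.
\]
This is a bounded Lipschitz domain. We have $\varphi=h$ on $K$. In each ball $B_2(Z_y)$, the domain coincides with the complement of $F$.

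We now describe $F$ near $Z_y$ at the scale $r^k$, $k\ge0$. Let $y_k\in K$ be the point with address $(i_{k+1},i_{k+2},\dots)$, and put
\[
F_k=r^{-k}(F-Z_y)+(y_k,0).
\]
Horizontally, this change of variables maps the piece of $K$ with initial letters $i_1,\dots,i_k$ onto $K$. A point of that piece which is mapped to $y'\in K$ acquires the height $h(y')-h(y_k)$.

\begin{lemma}\label{lem-geo}
Fix $\rho\ge1$. For all large $N_0$, all $y\in K$, and all $k\ge0$, we have
\[
B\cap\bigcup_{j\le i-\sqrt rN}(K_j\times\R)\ \subset\ B\cap F_k\ \subset\bigcup_{j\le i+\sqrt rN}(K_j'\times\R),
\]
where $i=i_{k+1}$ and $B$ is the ball of radius $\rho$ centered at $(y_k,0)$.
\end{lemma}

\begin{proof}
We work in the new variables, which do not change $L_0$ and $L$. By \eqref{height}, the points of $K_j$ have height at least $r^{-1/2}-2>\rho$ if $j\le i-\sqrt rN$. They have height less than $-\rho$ if $j>i+\sqrt rN$. The first statement gives the left inclusion.

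Let $(x,z)\in B\cap F_k$. There is a point $y'$ of the rescaled Cantor set, of height $h'$, with $z\le h'-L|x-y'|$. Then $h'\ge-\rho$, and
\[
L|x-y'|\le h'+\rho\le L_0(|x-y'|+\rho)+\rho.
\]
Hence $|x-y'|\le\delta\rho$. The rescaled Cantor set consists of $K$ and of a part at distance at least $\ell/(2r)$ from $K$. Since $\ell/r\to\infty$, we have $y'\in K$. As $h'\ge-\rho$, it follows that $y'\in K_j$ with $j\le i+\sqrt rN$. Finally, $\delta\rho<r\dist(K,\partial K')$ for large $N_0$, so $x\in K_j'$.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proof}

Let $y\in K$, and let $u\in H_0^m(\Omega)$ be a solution in $B_1(Z_y)$. For $k\ge0$ put
\[
u_k(X)=u(Z_y+r^kX),\qquad \alpha_k=[u_k]_1,\qquad b_k=\frac1{|B_{\sqrt r}|}\int_{B_{\sqrt r}}u_k.
\]
By Lemma~\ref{lem-geo}, the function $\zeta(x,z)=\sum_i\zeta_i(x+y_k)$ equals $1$ near the part of $B_1$ that lies outside the rescaled domain. By \eqref{count}, for $r\le\rho\le1$,
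\[
\|\zeta(\rho\,\cdot)\|_{H^m(B_1)}^2\le C\Bigl(\frac r\rho\Bigr)^s\Bigl(1+\Bigl(\frac\rho\ell\Bigr)^{d-1}\Bigr)
\le C\Bigl(\Bigl(\frac r\rho\Bigr)^s+\rho^{2m-1}\Bigr).
\]
Thus Lemma~\ref{lem-thin} applies, and
\begin{equation}\label{star}
[u_k-b_k]_\rho\le C(\rho+r/\rho)^\beta\alpha_k,\qquad r\le\rho\le1.
\end{equation}
In particular, $|b_k|\le C\alpha_k$.

Let $C_0$ be an upper bound for the uniform norms of $v[\gamma'\nu_t]$, where $0\le t\le J$ and $0\le\gamma'\le\capa\overline{B_2}$.

\begin{lemma}\label{lem-step}
Let $\varepsilon>0$. If $N_0$ is large enough, then for all $y$, $u$, and $k$ as above,
\[
|b_{k+1}-\lambda_{i_{k+2}}b_k|\le\varepsilon\alpha_k,\qquad \alpha_{k+1}\le C_0|b_k|+\varepsilon\alpha_k.
\]
\end{lemma}

\begin{proof}
Suppose that the statement fails along a sequence $N_0\to\infty$. Normalize $\alpha_k=1$ and write $i=i_{k+2}$. After passing to a subsequence,
\[
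b_k\to b,\qquad \gamma\to\gamma',\qquad i/N_0\to t,\qquad a_i\to a.
\]
Then also $y_{k+1}\to a$. Put $U(x,z)=u_{k+1}(x-y_{k+1},z)$. Estimate \eqref{star} says that
\[
[u_{k+1}-b_k]_\rho\le C(r\rho+1/\rho)^\beta,\qquad 1\le\rho\le1/r.
\]
By \eqref{cacc}, we may assume that $U\to U_0$ weakly in $H^m_{\mathrm{loc}}(\R^n)$ and strongly in $H^{m-1}_{\mathrm{loc}}(\R^n)$. Moreover, $[U_0-b]_\rho\to0$ as $\rho\to\infty$.

\emph{Step 1: $U_0$ satisfies \eqref{hom} with $\mu=\gamma'\nu_t$.} We use oscillating test functions, following D.~Cioranescu and F.~Murat \cite{CM}. Take $\chi\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$, and put $\chi_j(x)=\chi((x-a_j)/\ell)$. Define
\[
V^+=\sum_{j\le i+\sqrt rN}\chi_j\,\phi_*\Bigl(\frac{x-a_j}r\Bigr),\qquad
V=\sum_{j\le i-\sqrt rN}\chi_j\,U_K\Bigl(\frac{x-a_j}r\Bigr).
\]
The terms of each sum have disjoint supports. Since $d>2m$, Hardy's inequality shows that multiplication by $\chi_j$ is bounded in the energy norm, uniformly in $\ell$. Hence, in $\R^d$,
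\[
\|V\|_{H^m}^2\le CNr^s\le C,\qquad
\|V^+-V\|_{H^m}^2\le Cr^s(rN+\sqrt rN+1)\to0.
\]
The support of $V$ has measure at most $CN\ell^d\to0$. So $V\to0$ weakly in $H^m$ and strongly in $H^{m-1}$.

Fix $\phi\in C_c^\infty(\R^n)$. By Lemma~\ref{lem-geo}, $(1-V^+)\phi$ is an admissible test function for $U$ when $N_0$ is large. Therefore
\[
\cE(U,\phi)=\cE(U,V^+\phi)=\cE(U,V\phi)+o(1)=\cE(U\phi,V)+o(1).
\]
In the last step we used Leibniz' rule. Each extra term pairs either a bounded derivative of $U$ with a derivative of $V$ tending strongly to zero, or a strongly convergent derivative of $U$ with $\nabla^mV$, which tends weakly to zero.

Since $V$ does not depend on $z$, the quantity $\cE(U\phi,V)$ equals $\cE(f,V)$ computed in $\R^d$, where $f(x)=\int U\phi\,dz$. By the left inclusion in Lemma~\ref{lem-geo}, $f$ is a limit in $H^m$ of smooth functions vanishing near every $K_j$ with $j\le i-\sqrt rN$.

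Apply $(-\Delta)^m$ to the $j$-th term of $V$. The result is a distribution supported in $K_j$, which annihilates $f$, plus a smooth function $g_j$ supported in $\ell/4\le|x-a_j|\le\ell/2$. The total mass of the result is zero. Together with \eqref{decay}, this gives
\[
\int g_j=-\gamma r^s,\qquad |g_j|\le Cr^s\ell^{-d}\le C/\ell.
\]
So $\cE(f,V)=\int fg$, where $g=\sum g_j$.

We have $\int|g_j|\le Cr^s$ and $r^s=\Theta/N_0$. By \eqref{equi}, $g\to-\gamma'\nu_t$ weakly as measures. The support of $g$ lies in the $\ell$-neighborhood of the spheres and $|g|\le C/\ell$, so the trace inequality shows that $g$ is bounded in $H^{-1}$. Since $m\ge2$, the functions $f$ converge strongly in $H^1$ to $\int U_0\phi\,dz$. Hence
\[
\cE(U_0,\phi)=-\gamma'\iint U_0\phi\,d\nu_t\,dz.
\]

\emph{Step 2: conclusion.} Let $v=v[\gamma'\nu_t]$. Lemma~\ref{lem-liou}, applied to $U_0-bv$, gives $U_0(x,z)=bv(x)$. Thus $\lim\alpha_{k+1}\le C_0|b|$.

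By \eqref{star} with $k+1$ in place of $k$, the number $b_{k+1}$ differs from the mean of $u_{k+1}$ over $B_\rho$ by at most $C(\rho+r/\rho)^\beta$. Letting $N_0\to\infty$ and then $\rho\to0$, we get $b_{k+1}\to bv(a)$. Also $\lambda_i\to v(a)$. So both inequalities of the lemma hold for large $N_0$ in the subsequence, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm-3}
Let $m\ge2$ and $d>2m$, and let the radii be such that all $A_j\ne0$. If $Q(p_m)>1$, then the conclusion of Theorem~\ref{thm-1} holds in $\R^{d+1}$. If $Q(2+1/m)>1$, then the conclusion of Theorem~\ref{thm-2} holds in $\R^{d+1}$.
\end{theorem}

\begin{proof}
Let $p_0=p_m$ in the first case and $p_0=2+1/m$ in the second. Take $\Theta$, $q$, $\lambda_*$ from Lemma~\ref{lem-sum} for $p=p_0$. Put $\Lambda=\max\{2,4C_0/\lambda_*\}$. Choose $\varepsilon>0$ so that
\[
\varepsilon\Lambda\le\min\{\lambda_*/2,C_0\},\qquad q\,(1-\varepsilon\Lambda/\lambda_*)^{p_0}>1.
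\]
Then, for large $N_0$, the positive numbers $\kappa_i=|\lambda_i|-\varepsilon\Lambda$ satisfy
\begin{equation}\label{gain}
r^s\sum_{i=1}^N\kappa_i^{p_0}>1.
\end{equation}

\emph{Step 1: the solution.} Let $Z=Z_y$ for the point $y$ with address $(1,1,1,\dots)$. Let $\psi\in C_c^\infty(B_2(Z))$ be a translate of a fixed function, with $\psi=1$ on $B_{3/2}(Z)$. Put $u=\psi-w_\psi\in H^m_0(\Omega)$. Then $u$ is a solution in $B_{3/2}(Z)$, and it minimizes $\cE(\psi-u)$ over $H_0^m(\Omega)$.

By Lemma~\ref{lem-geo}, the function $\psi(1-\sum_{j\le1+\sqrt rN}\zeta_j)$ belongs to $H_0^m(\Omega)$. Hence
\[
\cE(\psi-u)\le C(1+\sqrt rN)r^s\to0,
\]
and Sobolev's inequality gives $\|u-1\|_{L^2(B_{3/2}(Z))}\to0$.

Now let $y$ be any point with $i_1=i_2=1$. Then $|Z_y-Z|\le Cr$, so $u$ is a solution in $B_1(Z_y)$ and $\alpha_0\to1$. By \eqref{star}, also $b_0\to1$. Both limits are uniform in such $y$. We now fix $N_0$ so large that \eqref{gain} and Lemma~\ref{lem-step} hold, and that
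\[
b_0\ge1/2,\qquad \alpha_0\le\Lambda b_0
\]
for all such $y$. The domain is now fixed. The constants below may depend on it, but not on $k$ or $y$.

\emph{Step 2: growth along each address.} Suppose that $\alpha_k\le\Lambda|b_k|$. Then Lemma~\ref{lem-step} gives
\[
|b_{k+1}|\ge\kappa_{i_{k+2}}|b_k|\ge\tfrac12\lambda_*|b_k|,\qquad
\alpha_{k+1}\le2C_0|b_k|\le\Lambda|b_{k+1}|.
\]
By induction, for all $y$ with $i_1=i_2=1$ and all $k\ge2$,
\begin{equation}\label{growth}
\alpha_k\ge c|b_k|\ge c'\,\kappa_{i_3}\kappa_{i_4}\cdots\kappa_{i_{k+1}}.
\end{equation}

\emph{Step 3: summation.} Let $k$ be large. For each word $(1,1,i_3,\dots,i_{k+1})$, choose a point $y\in K$ whose address begins with this word. Let $D_y\subset\R^d$ be the ball of radius $r^k$ centered at $y$. Two such balls are disjoint unless the first $k$ letters of their words agree. Hence each point of $\R^d$ lies in at most $N$ of them.

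For almost every $x$, the function $u(x,\cdot)$ belongs to $H^m(\R)$ and vanishes for $z\le\varphi(x)$. In $B_{r^k}(Z_y)$ we have $z-\varphi(x)\le(1+L)r^k$. For large $k$, the vertical segments joining the points of $\Omega\cap B_{r^k}(Z_y)$ to the graph lie in $B_{3/2}(Z)$, where $u=1-w_\psi$. They also lie in the nontangential regions of their lower endpoints. By Taylor's formula, in $B_{r^k}(Z_y)$,
\[
|u(x,z)|\le Cr^{k(m-1)}(\nabla^{m-1}w_\psi)^*(x,\varphi(x)).
\]
For $p\ge2$, H\"older's inequality then gives
\[
\int_{D_y}\bigl((\nabla^{m-1}w_\psi)^*(x,\varphi(x))\bigr)^p\,dx\ge c\,r^{k(d-p(m-1))}\alpha_k^p.
\]
Summing over the words and using \eqref{growth}, we obtain
\[
\int_{\partial\Omega}\bigl((\nabla^{m-1}w_\psi)^*\bigr)^p\ge c\Bigl(r^{d-p(m-1)}\sum_{i=1}^N\kappa_i^p\Bigr)^{k-1}.
\]
For $p=p_m$ we have $d-p(m-1)=s$. So, in the first case, \eqref{gain} shows that the expression in parentheses exceeds $1$ for $p=p_m$. By continuity, it exceeds $1$ for some $2<p<p_m$. Letting $k\to\infty$, we see that the integral is infinite.

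In the second case we use instead
\[
|u(x,z)|\le Cr^{k(m-1)}\int_{\varphi(x)}^{\varphi(x)+(1+L)r^k}|\nabla^mw_\psi(x,z')|\,dz'.
\]
H\"older's inequality and the same summation give
\[
\int_\Omega|\nabla^mw_\psi|^p\ge c\Bigl(r^{n-pm}\sum_{i=1}^N\kappa_i^p\Bigr)^{k-1}.
\]
Since $n-pm=s$ for $p=2+1/m$, we conclude as before.
\end{proof}

Theorems~\ref{thm-1} and~\ref{thm-2} follow from Theorem~\ref{thm-3} and Lemma~\ref{lem-Q}. The condition $s\ge22$ means that $n\ge2m+23$.

\section{Final remarks}\label{sec-last}

Theorem~\ref{thm-3} is valid for all $m\ge2$, but we have not found radii with $Q(p_m)>1$ for $m=2$ or $m=3$. So the present paper does not decide whether $(D)_4$ for the biharmonic operator, or $(D)_3$ for $\Delta^3$, is solvable in every bounded Lipschitz domain of every dimension.

For $m\ge4$ and $n\ge n_0(m)$, Theorem~\ref{thm-1} shows that the critical exponent is strictly smaller than $p_m$, but it does not determine its value. The ratio $r$ is chosen by a compactness argument, so the proof gives no explicit bound for $p_m-p$.

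Finally, for large $m$, the first dimension in which $(D)_{p_m}$ can fail lies between $2m+3$ and $2m+23$, by \cite{She1} and Theorem~\ref{thm-1}. The upper bound was obtained with only two spheres, and we do not expect it to be optimal.

\end{document}
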